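\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\sG}{\mathscr G}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\BK}{\mathrm{BK}}
\DeclareMathOperator{\Sel}{Sel}
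\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title[Anticyclotomic twists of arbitrary infinity type]{Anticyclotomic twists of Hilbert modular forms of arbitrary infinity type at inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the generic Bloch--Kato Selmer rank of the anticyclotomic twists of a non-CM Hilbert newform, over any totally real field and for every infinity type outside the range of Heegner cycles. For a positive density of primes $p$ and all but finitely many twists in an anticyclotomic tower, the rank is one if the root number is $-1$ and zero otherwise, and the $p$-part of the Tate--Shafarevich group is trivial. The main tool is a congruence at inert primes which changes the infinity type but preserves the Bloch--Kato condition modulo $p$.
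\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $F$ be a totally real field of degree $d$, let $K/F$ be a totally imaginary quadratic extension, and let $f$ be a Hilbert newform over $F$ with trivial central character and even weights $k_\tau\ge2$. Let $\chi$ be a character of $\A_K^\times/K^\times\A_F^\times$. Its component at a real place $\tau$ of $F$ is $(z/\bar z)^{\pm j_\tau}$ with $j_\tau\ge0$. Write $\epsilon(f,\chi)$ for the root number of $L(f/K,\chi,s)$ and put
\[
\Sigma=\Sigma(f,\chi):=\{\tau : j_\tau\ge k_\tau/2\}.
\]
Heegner cycles and toric periods on definite quaternion algebras are attached to the case $\Sigma=\emptyset$, which we call the \emph{Heegner range}. This paper is about the other $2^d-1$ possibilities for $\Sigma$.

\medskip
Fix a prime $p$ and an isomorphism $\iota:\mathbb C\cong\bar\Q_p$, so that each $\tau$ determines a prime $\fp_\tau\mid p$ of $F$. Let $E/\Q_p$ be a finite extension, enlarged whenever necessary, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Let $V_f$ be the $G_F$-representation attached to $f$, normalized to have cyclotomic determinant, with a stable lattice $T_f$ and reduction $\bar T_f$. With $\hat\chi$ the $p$-adic avatar of $\chi$, set
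\[
V_{f,\chi}:=V_f|_{G_K}\otimes\hat\chi,
\]
and define $T_{f,\chi}$ and $\bar T_{f,\chi}$ likewise. One expects $L(f/K,\chi,s)$ to have, generically in $\chi$, the least central order of vanishing that its sign allows. The Bloch--Kato conjecture then gives $(1-\epsilon(f,\chi))/2$ as the generic dimension of $\Sel_\BK(K,V_{f,\chi})$. We write $\Sha(T_{f,\chi})$ for the quotient of $\Sel_\BK(K,V_{f,\chi}/T_{f,\chi})$ by its maximal divisible subgroup.

\subsection{Main results}
We prove this prediction in anticyclotomic towers, provided that the primes $\fp_\tau$ with $\tau\in\Sigma$ are inert in $K$. The norm of a prime $w$ of $F$ is denoted by $q_w$.

\begin{ass}\label{ass}
We impose the following conditions on $p$ and $\iota$.
\begin{enumerate}[(i)]
\item $p$ is unramified in $K$, prime to the conductors of $f$ and $\chi$, and $p>\max\{5,2k_\tau,4j_\tau+1\}$ for all $\tau$.
\item For $\tau\in\Sigma$, the prime $\fp_\tau$ has degree one and is inert in $K$.
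\item The image of $G_F$ on $\bar T_f$ contains a conjugate of $\SL_2(\F_p)$, and some element of $G_F\smallsetminus G_K$ has eigenvalues $1$ and $a$ with $a^2\ne1$.
\item Let $w$ be a prime of $F$, non-split in $K$, at which $f$, $\chi$ or $K/F$ ramifies. Then $p\nmid q_w^2-1$, and if the trivial character of $G_{K_w}$ is a constituent of $\bar T_{f,\chi}$, it is a constituent of $V_{f,\chi}$.
\end{enumerate}
\end{ass}

Fix a prime $\fl\nmid p$ of $F$, with $F_\fl=\Q_\ell$, at which $f$ is unramified. Let $\Gamma^-\cong\Z_\ell$ be the Galois group of the anticyclotomic $\Z_\ell$-extension of $K$ unramified outside $\fl$. Twisting by a finite order character of $\Gamma^-$ does not change $\epsilon(f,\chi)$.

\begin{theorem}\label{main}
Suppose that $\Sigma\neq\emptyset$ and that Assumption \ref{ass} holds. Then, for all but finitely many finite order characters $\nu$ of $\Gamma^-$,
\[
\dim_E\Sel_\BK(K,V_{f,\chi\nu})=
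\begin{cases}1&\text{if }\epsilon(f,\chi)=-1,\\ 0&\text{if }\epsilon(f,\chi)=+1,\end{cases}
\qquad\text{and}\qquad \Sha(T_{f,\chi\nu})=0 .
\]
\end{theorem}

No ordinarity or non-vanishing hypothesis is made. The conductors of $f$ and $\chi$ and the discriminant of $K/F$ need not be squarefree or coprime. Moreover, Assumption \ref{ass} can be met for every non-CM form.

\begin{corollary}\label{cor}
Let $f$ be a non-CM newform, let $\chi$ satisfy $\Sigma\ne\emptyset$, and let $\fl$ be a prime with $F_\fl=\Q_\ell$ at which $f$ is unramified. There is a set of primes $p$ of positive density such that, for every $\iota$ and all but finitely many ring class characters $\nu$ of $\fl$-power conductor,
\[
\dim_E\Sel_\BK(K,V_{f,\chi\nu})=\tfrac12\big(1-\epsilon(f,\chi\nu)\big),\qquad \Sha(T_{f,\chi\nu})=0.
\]
\end{corollary}

The idea of the proof is to move $(f,\chi)$ into the Heegner range by a congruence. We find a pair $(g,\xi)$, congruent to $(f,\chi)$, in which $(k_\tau,j_\tau)$ has become $(2j_\tau-k_\tau+2,\,0)$ for each $\tau\in\Sigma$. In exchange, $g$ is supercuspidal and $\xi$ is tamely ramified at $\fp_\tau$. The local signs at $\tau$ and at $\fp_\tau$ both change, which is possible only because $\fp_\tau$ does not split. Although the two representations have different Hodge--Tate weights and inertial types, we show that their Bloch--Kato conditions at $\fp_\tau$ agree modulo $\varpi$ (Theorem \ref{local}).

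\medskip
Section \ref{sec:curves} contains the facts on Shimura curves that we need. In Sections \ref{sec:classes} and \ref{sec:theta} we prove a vanishing theorem for residual Selmer groups in the Heegner range, allowing arbitrary ramification at $p$. Section \ref{sec:local} proves the local comparison, and Section \ref{sec:proof} combines these results.

\subsection{Relation with previous works and future perspectives}
Over $\Q$, the condition $\Sigma\neq\emptyset$ reads $j\ge k/2$. Rank zero results in this range were obtained by Castella--Hsieh \cite{CH18a} for $p$ split in $K$. For the sign $-1$, Castella--Do \cite{CD23} constructed an Euler system of diagonal cycles at split ordinary primes. Marannino \cite{Mar25}, whose paper is our starting point, adapted it to inert ordinary primes and deduced rank one from the non-vanishing of a $p$-adic $L$-value. These two works use the Euler system theory of Jetchev--Nekov\'a\v r--Skinner, which we do not need. The totally real case is proposed as future work in \cite{CD23}; see \cite{Do26} for Hecke characters of biquadratic fields. We know of no earlier rank one result for general $F$ and $\Sigma$.

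In the Heegner range, generic non-vanishing (Mazur's conjecture) was proved in parallel weight two by Cornut--Vatsal \cite{CV07}, and Selmer groups are bounded in \cite{Nek12,Tam19,Wan19}, among other works. Section \ref{sec:classes} follows the level raising method of Bertolini--Darmon \cite{BD05}. Section \ref{sec:theta} follows Vatsal \cite{Vat03}, as extended in \cite{CH18b,Hun17}. We include proofs because we need forms of higher weight which are supercuspidal at $p$.

Comparing congruent representations through their local conditions is the method of Mazur--Rubin \cite{MR07}, and changing the weight through Jordan--H\"older factors goes back to \cite{AS86}. The result closest to Theorem \ref{local} is the local sign decomposition of \cite{BKNO25} in rank two, where only two Lagrangians exist. In our rank four situation they form two projective lines, so a sign does not determine them. Our choice of congruence was suggested by Serre's restriction of modular forms to supersingular points \cite{Ser96}, and our use of monodromy on Kisin modules is modelled on \cite{GLS15,LLLM18}.

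Several questions remain open. We do not prove that the central derivatives are non-zero, nor that the generator of the Selmer group is the class of an algebraic cycle. The exceptional set of characters is not effective, and for an individual $\chi$ our result does not imply that of \cite{Mar25}. It would also be interesting to remove the degree one condition in Assumption \ref{ass}(ii).

\section{Shimura curves and their cohomology}\label{sec:curves}

All newforms have trivial central character and even weights, and all Hecke characters are anticyclotomic. In this section $(g,\xi)$ is any such pair with $\bar T_g$ absolutely irreducible, and $p\ge7$ is unramified in $K$. The cyclotomic character has Hodge--Tate weight $1$.

Put $C=\widehat K^\times/\widehat F^\times$ (finite id\`eles) and $C_w=K_w^\times/F_w^\times$. Let $C_w^\circ\subset C_w$ be the maximal compact subgroup, $C^\circ=\prod_w C_w^\circ$ and $C^{\circ,\fl}=\prod_{w\ne\fl}C_w^\circ$. Then $\Gamma^-$ is the torsion-free quotient of
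\[
\sG:=C/K^\times C^{\circ,\fl}.
\]
In particular its characters are trivial on $C_w$ when $w\ne\fl$ is non-split.

\subsection{Galois representations and Selmer groups}
Let $\pi_g$ be the automorphic representation of $g$. The representation $V_g$ satisfies local-global compatibility and is pure of weight $-1$ at all finite places \cite{Car86b,Tay89,Bla06,Kis08,Sai09}. Its Hodge--Tate weights at a place $\tau$ of weight $2h$ are $h$ and $1-h$. By purity,
\begin{equation}\label{purity}
H^1(K_w,V_{g,\xi})=0\quad(w\nmid p),\qquad H^1_f(K_w,V_{g,\xi})=H^1_g(K_w,V_{g,\xi})\quad(w\mid p).
\end{equation}
Here $w$ is a prime of $F$, and we sum over the primes of $K$ above it.

The $G_F$-module $T_g\otimes\Ind_K^F\hat\xi$ is symplectic self-dual. By Shapiro's lemma and local duality, $H^1(K_w,\bar T_{g,\xi})$ is therefore a non-degenerate quadratic space. The image $\cL_w(g,\xi)$ of $H^1_f(K_w,T_{g,\xi})$ in it is Lagrangian \cite[Proposition 3.8]{BK90}. It is the unramified subspace if $w\nmid p$ and $V_{g,\xi}$ is unramified at $w$. These local conditions cut out
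\[
\Sel(g,\xi):=\Sel_\BK(K,V_{g,\xi}/T_{g,\xi})[\varpi]\subset H^1(K,\bar T_{g,\xi}).
\]
Complex conjugation identifies the groups attached to $\xi$ and $\xi^{-1}$, so the normalization of class field theory will not matter.

\subsection{Root numbers and types}
For a finite set $S$ of primes of $F$, let $B_S$ be the quaternion algebra with finite ramification set $S$ which is totally definite if $|S|\equiv d\pmod 2$, and is split at one fixed real place and no other otherwise. Put $G_S=B_S^\times/F^\times$, as an algebraic group over $F$.

Let $S(g,\xi)$ be the set of primes $w$ with $\Hom_{C_w}(\pi_{g,w},\xi_w^{-1})=0$. By Tunnell and Saito \cite{Tun83,Sai93}, $w\in S(g,\xi)$ if and only if $w$ is non-split and $\pi_{g,w}$ has a Jacquet--Langlands transfer to the division algebra containing $\xi_w^{-1}$. Moreover
\begin{equation}\label{sign}
\epsilon(g,\xi)=(-1)^{|S(g,\xi)|+d-|\Sigma(g,\xi)|}.
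\end{equation}

\begin{defi}\label{adapted}
Let $S=S(g,\xi)$ and embed $K$ in $B_S$. For $w\ne\fl$, choose a line in the transfer of $\pi_{g,w}$ to $G_S(F_w)$ on which $C_w^\circ$ acts by $\xi_w^{-1}$. It exists by the above if $w$ is non-split, and by the Kirillov model otherwise. Let $U_w$ be its stabilizer in a maximal compact subgroup containing $C^\circ_w$, and let $\theta_w^{-1}$ be the character of $U_w$ on this line. If $g$, $\xi$ and $K/F$ are unramified at $w$, and also for $w=\fl$, take $U_w$ hyperspecial and the spherical line. We call $(U_w,\theta_w)$ the \emph{type of $(g,\xi)$} at $w$.
\end{defi}

\subsection{Cohomology}
Let $U=\prod U_w\subset G_S(\widehat F)$ be open and compact. We always make $U$ neat by replacing $U_{w_0}$ with a torsion-free principal congruence subgroup. Here $w_0\nmid p\fl$ is an auxiliary prime, split in $K$, at which all data are unramified and $p\nmid q_{w_0}-1$. Let $X_U$ be the associated finite set or Shimura curve over $F$. A finitely generated $\cO$-module $W$ with a continuous action of $U$ defines a local system on $X_U$. We put
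\[
H(U,W):=H^0(X_U,W)\quad\text{or}\quad H^1(X_{U,\bar F},W(1)),
\]
according as $B_S$ is definite or not. In the first case this is the space of functions $\Phi:G_S(F)\backslash G_S(\widehat F)\to W$ with $\Phi(yu)=u^{-1}\Phi(y)$.

The eigenvalue $a_w(g)$ of a good Hecke operator $T_w$ on $g$ is the trace of arithmetic Frobenius on $V_g$. Let $\fm=(\varpi,T_w-a_w(g))$. On functions that factor through the reduced norm, the eigenvalues have the form $\mu(w)(1+q_w)$ with $\mu$ a character of order at most two, so $\fm$ does not occur. Hence the cohomology of $X_U$ in the other degrees vanishes at $\fm$, and
\begin{equation}\label{exact}
W\longmapsto H(U,W)_\fm\quad\text{is exact.}
\end{equation}
Write $\sigma_h=\Sym^{2h-2}\otimes\det^{1-h}$. We call $W$ \emph{locally algebraic} if it is a lattice in $\bigotimes_\tau\sigma_{h_\tau}\otimes W_{\rm sm}$ with $W_{\rm sm}$ smooth. Then $H(U,W)_\fm$ is torsion-free. The newforms $g'$ contributing to it are those of weights $2h_\tau$, with $\bar T_{g'}\cong\bar T_g$, which have a transfer $\pi'$ to $G_S$ satisfying $(\pi'\otimes W_{\rm sm})^U\ne0$. In the curve case, $H(U,W)_\fm[1/p]$ is a direct sum of copies of the $V_{g'}$ \cite{Car86b}.

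\subsection{Level raising}\label{sub:raise}
Suppose that $B_S$ is definite and $W$ is locally algebraic. Let $\Phi\in H(U,W)$ be an eigenform belonging to $g$ and not divisible by $\varpi$. A subscript $N$ denotes reduction modulo $\varpi^N$, and $T=T_g$.

Call a prime $\fq\nmid p\fl$, of norm $q$, \emph{$N$-admissible} if all the data are unramified at $\fq$, it is inert in $K$, and
\[
p\nmid q^2-1,\qquad a_\fq(g)\equiv q+1\pmod{\varpi^N}.
\]
As a $G_{K_\fq}$-module, $T_N$ is then $\cO_N\,e\oplus\cO_N(1)$, with $e$ invariant.

Let $X$ be the Shimura curve of $G_{S\cup\{\fq\}}$, with level $U$ away from $\fq$ and the units of the maximal order at $\fq$. We use the \v Cerednik--Drinfeld theorem in the following form (\cite{Var98}, \cite[Section 1]{Nek12}). The curve $X_{K_\fq}$ has a regular, strictly semistable model whose components are projective lines. Its dual graph is
\[
G_S(F)\backslash\big(\mathscr T\times\Z/2\times G_S(\widehat F^{\fq})/U^\fq\big),
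\]
with $\mathscr T$ the tree of $G_S(F_\fq)$, compatibly with level structures and Hecke operators away from $\fq$. Thus $W$ extends to the model and comes from the graph. Forgetting the factor $\Z/2$, we label the components by elements $y\in G_S(\widehat F)$.

\begin{proposition}\label{raise}
There is an injective $G_F$-map $\omega:T_N\to H^1(X_{\bar F},W_N(1))_\fm$ with the following property. The class $\omega(e)$ comes from a unique $\beta\in H^1(X_{K_\fq^\ur},W_N(1))_\fm$, and if $x\in X(K_\fq^\ur)$ reduces to a component with label $y$, then
\[
x^*\beta=\Phi(y)\quad\text{in}\quad H^1(K_\fq^\ur,W_N(1))=W_N.
\]
In particular, $g$ is congruent to a newform contributing to $H^1(X_{\bar F},W(1))_\fm$, and such a form is an unramified twist of Steinberg at $\fq$.
\end{proposition}

\begin{proof}
Let $\bar X$ be the geometric special fibre, and let $\mathcal C$ be the sum of the stalks of $W_N$ over its components. Purity and proper base change give an exact sequence
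\[
0\to H^1(\bar X,W_N(1))\to H^1(X_{K_\fq^\ur},W_N(1))\xrightarrow{\ \partial\ }\mathcal C\to\mathcal C .
\]
Here $\partial$ is the residue map, and the last map is the intersection matrix, that is, the adjacency operator minus $q+1$. It kills $\Phi$ because $\fq$ is $N$-admissible.

The Frobenius of $K_\fq$ acts by $q^2$ on the first term and trivially on $\mathcal C$. So $\Phi$ has a unique Frobenius-invariant lift $\beta$. By uniqueness, $\beta$ is killed by the ideal $I=(\varpi^N,T_w-a_w(g))_{w\ne\fq}$. A point $x$ as in the statement extends to a section meeting one component transversally, which gives the formula for $x^*\beta$. Since $H^0(X_{\bar F},W_N)_\fm=0$, the class $\beta$ is determined by its image in geometric cohomology.

As $\bar T$ is absolutely irreducible, $H^1(X_{\bar F},W(1))_\fm$ is the tensor product of the rank two Galois representation over the Hecke algebra with a Hecke module, and this representation is determined modulo $I$ by its trace (\cite{Car94}, \cite[Section 5]{Sch18}). Hence
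\[
H^1(X_{\bar F},W_N(1))[I]=T_N\otimes_\cO M
\]
with trivial Galois action on $M$. The $G_{K_\fq}$-invariants are $e\otimes M$. Thus $\beta=e\otimes m$, and we put $\omega(t)=t\otimes m$. This map is injective, as $\varpi^{N-1}\beta\neq0$.
\end{proof}

\section{The construction of the cohomology classes}\label{sec:classes}

This section and the next prove the following statement, in which $g$ and $\xi$ may be ramified at $p$.

\begin{theorem}\label{heegner}
Let $p\ge7$ be unramified in $K$. Suppose that $\Sigma(g,\xi)=\emptyset$, that $\epsilon(g,\xi)=+1$, that $g$ is unramified at $\fl$, and that $\bar T_g$ satisfies Assumption \ref{ass}(iii). Then $\Sel(g,\xi\nu)=0$ for all but finitely many finite order characters $\nu$ of $\Gamma^-$.
\end{theorem}

\subsection{Theta values}
Put $S=S(g,\xi)$. By \eqref{sign}, $B_S$ is definite. Let $(U_w,\theta_w)$ be the types of $(g,\xi)$ and let $W_E=\bigotimes\sigma_{h_\tau}\otimes\bigotimes\theta_w$, where the $2h_\tau$ are the weights of $g$. The lines of Definition \ref{adapted} give an eigenform $\Phi$ with values in $W_E$.

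The torus acts on $\sigma_h$ through the characters $(z/\bar z)^i$ with $|i|<h$. Since $\Sigma(g,\xi)=\emptyset$, there is a non-zero $\lambda:W_E\to E$ with $\lambda\circ c=\hat\xi(c)\lambda$ for $c\in C^{\circ,\fl}$. Scale $\Phi$ so that $\phi:=\lambda\circ\Phi$ is $\cO$-valued with non-zero reduction $\bar\phi$. Then $\Phi$ takes values in
\[
W:=\{x\in W_E:\lambda(ux)\in\cO\text{ for all }u\in U\},
\]
which is a lattice because $W_E$ is irreducible, and $\Phi$ is not divisible by $\varpi$.

Write $\cO_{K,\fl}=\Z_\ell+\Z_\ell\vartheta$. Identify $B_{S,\fl}$ with $M_2(\Q_\ell)$ so that $K_\fl$ acts by multiplication in the basis $(1,\vartheta)$, and take $U_\fl=\mathrm{PGL}_2(\Z_\ell)$. Put
\[
y_m=\mathrm{diag}(1,\ell^m)\in G_S(F_\fl),\qquad C_m=C_\fl\cap y_mU_\fl y_m^{-1}.
\]
Thus $C_m$ is the image of $(\Z_\ell+\ell^m\cO_{K,\fl})^\times$.

Let $\nu$ be a character of $\Gamma^-$, let $m$ be minimal with $\nu(C_m)=1$, and put $\psi=\hat\xi\nu$. We take the order of $\nu$ so large that $\xi(C_m)=1$ and $\bar\psi^4$ is ramified at $\fl$. Define
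\[
\Theta(\nu):=\sum_{c\in\sG/C_m}\bar\psi(c)\,\bar\phi(cy_m)\in\bar\F_p .
\]

\subsection{The classes and the explicit reciprocity law}
Let $\fq$ be $N$-admissible, with $X$ and $\omega$ as in Section \ref{sub:raise}. Embed $K$ in $B_{S\cup\{\fq\}}$ and let $z_0\in\mathbb C\smallsetminus\mathbb R$ be a fixed point of $K^\times$. The uniformization can be chosen compatibly with the two embeddings of $K$. For $y\in G_S(\widehat F^\fq)$, the CM point $[z_0,y]$ is then rational over $K_\fq$ and reduces to a component with label $y$ \cite[Section 1]{Nek12}.

Let $Z\subset X_K$ be the closed point whose geometric points are the $[z_0,cy_m]$, $c\in C$. The representative $cy_m$ identifies the stalk of $W$ at such a point with $W$. By Shimura's reciprocity law, the functionals $\psi(c)\lambda$ on these stalks add up to a $G_K$-map
\[
\Lambda:H^0(Z_{\bar K},W)\to\cO(\psi).
\]
Since $T^*(1)=T$, and the cohomology of $X_{\bar F}$ at $\fm$ lies in degree one, the Hochschild--Serre spectral sequence lets us view $\omega$ in $H^1(X,W_N\otimes T)$. We set
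\[
\kappa_\fq:=\Lambda(\omega|_Z)\in H^1(K,T_N\otimes\psi)
\]
and write $\bar\kappa_\fq$ for its reduction modulo $\varpi$.

\begin{lemma}\label{recip}
If $\Theta(\nu)\ne0$, then $\bar\kappa_\fq$ is ramified at $\fq$.
\end{lemma}
\begin{proof}
Restrict $\kappa_\fq$ to inertia and pair it with $e$. By Proposition \ref{raise} the result is $\sum\psi(c)\phi(cy_m)$, summed over the geometric points of $Z$. These points cover $\sG/C_m$ with degree dividing $[C^\circ_{w_0}:C^\circ_{w_0}\cap U_{w_0}]$, which is prime to $p$. So the sum reduces to a non-zero multiple of $\Theta(\nu)$.
\end{proof}

\subsection{Local conditions}
\begin{lemma}\label{conditions}
Given $\nu$, there is an $N$ such that, for every $N$-admissible $\fq$ and every $w\ne\fq$, the localization of $\bar\kappa_\fq$ lies in $\cL_w(g,\xi\nu)$.
\end{lemma}
\begin{proof}
Suppose first that $w\nmid p\fl w_0$ and that $g$, $\xi$ and $K/F$ are unramified at $w$. Then $X$ has a smooth proper model at $w$ to which $W$ extends \cite{Car86a}. Over $F_w^\ur$ the class $\omega$ extends to this model, so it vanishes at every $F_w^\ur$-point. The points of $Z$ are of this kind, so $\kappa_\fq$ is unramified at $w$.

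The remaining primes form a finite set independent of $\fq$ and $N$. For each of them we define finite sets $D_N\subset H^1(K_w,T_N\otimes\psi)$, compatible under reduction, which contain the localizations of all the $\kappa_\fq$ and satisfy
\[
\varprojlim D_N\subset H^1_f(K_w,T\otimes\psi).
\]
This suffices: by finiteness, for large $N$ the image of $D_N$ in $D_1$ is the image of the limit. If $w\nmid p$, take the whole group and use \eqref{purity}.

Let $w\mid p$, and work at one prime of $K$ above $w$. Consider the exact sequence
\[
H^0(X_{\bar K},W(1))\to H^0(Z_{\bar K},W(1))\to H^1_c((X\smallsetminus Z)_{\bar K},W(1))\to H^1(X_{\bar K},W(1))\to0 .
\]
The first term is unramified at $\fl$, so $\Lambda$ kills its image. Pushing out by $\Lambda$ gives a lattice $\cE$ in an extension
\[
0\to\cO(1)\otimes\psi\to\cE\to H^1(X_{\bar K},W(1))_\fm\to0 .
\]
Up to sign, $\kappa_\fq$ is the class of the preimage of $\omega(T_N)$ in $\cE_N$.

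The local system $W[1/p]$ is de Rham \cite[Theorem 1.2]{LZ17}. So is the cohomology of a de Rham local system on a smooth variety \cite[Theorem 1.1]{DLLZ23}. By Poincar\'e duality, $\cE[1/p]$ is de Rham. Its constituents are $\psi(1)$ and representations $V_{g'}$, where $g'$ has fixed weight and bounded level at $w$. They have finitely many inertial types. Hence there are a finite extension $K'$ of our local field and an integer $b$, independent of $\fq$ and $N$, such that $\cE[1/p]$ is semistable over $K'$ with Hodge--Tate weights in $[-b,b]$.

Call a finite $G_{K'}$-module \emph{good} if it is the quotient of two stable lattices in a semistable representation with weights in $[-b,b]$. Let $D_N$ consist of the extensions of $T_N$ by $\cO_N(1)\otimes\psi$ that are good. By the main theorem of \cite{Liu07}, a lattice all of whose reductions modulo $p^n$ are good is semistable. So $\varprojlim D_N$ lies in $H^1_g$, which equals $H^1_f$ by \eqref{purity}.
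\end{proof}

\subsection{Bounding the Selmer group}
\begin{proposition}\label{bound}
If $\Theta(\nu)\ne0$, then $\Sel(g,\xi\nu)=0$.
\end{proposition}
\begin{proof}
Let $s$ be a cocycle representing a non-zero element of $\Sel(g,\xi\nu)$. Take $N$ as in Lemma \ref{conditions}, and let $K_N/K$ be the extension cut out by $T_N$ and $\bar\psi$. It is Galois over $F$. Since $\SL_2(\F_p)$ is perfect, some element of $\Gal(K_N/K)$ acts by $-1$ on $T_N$ and lies in the kernel of $\bar\psi$. This element is central, so $H^1(K_N/K,\bar T\otimes\bar\psi)=0$ and $s|_{G_{K_N}}\ne0$.

Let $\sigma\in G_F\smallsetminus G_K$ be as in Assumption \ref{ass}(iii). Replacing it by $\lim\sigma^{p^{n!}}$, we may assume that it has eigenvalue $1$ on $T$. The maps
\[
\rho\mapsto s(\rho),\qquad \rho\mapsto\sigma\,s(\sigma^{-1}\rho\sigma)
\]
are non-zero $G_K$-equivariant homomorphisms from $G_{K_N}$ to $\bar T\otimes\bar\psi$ and to $\bar T\otimes\bar\psi^{-1}$. The targets are irreducible, and they are not isomorphic because $\bar\psi^4\ne1$. So the joint image spans their direct sum. Now
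\[
s\big((\sigma\rho)^2\big)=s(\sigma^2)+\sigma^2\big(s(\sigma^{-1}\rho\sigma)+s(\rho)\big).
\]
We can therefore choose $\rho\in G_{K_N}$ for which this is non-zero in the line $\bar T/(\sigma^2-1)\bar T$. Chebotarev's theorem, applied to $\sigma\rho$, gives an $N$-admissible $\fq$ at which $s$ has non-zero localization.

The space $H^1(K_\fq,\bar T\otimes\bar\psi)$ is a plane, whose unramified line is its own orthogonal complement and is spanned by $s$. By Lemma \ref{recip}, $s$ pairs non-trivially with $\bar\kappa_\fq$ at $\fq$. By Lemma \ref{conditions}, all other local pairings vanish. This contradicts global reciprocity.
\end{proof}

\section{Non-vanishing of the theta values}\label{sec:theta}

Call $c\in C$ \emph{rational} if $c_\fl$ lies in the image of $K^\times$.

\begin{lemma}\label{rational}
A rational element whose image in $\sG$ is torsion has trivial image. Moreover, $C_w$ has infinite image in $\Gamma^-$ for every $w$ split in $K$.
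\end{lemma}
\begin{proof}
We may assume that $c_\fl=1$. If $c^n\in xC^{\circ,\fl}$ with $x\in K^\times/F^\times$, the component at $\fl$ shows that $x=1$. As $C/C^\circ$ is torsion-free, $c\in C^{\circ,\fl}$. For $w\ne\fl$ split, the same argument shows that an element of $C_w\smallsetminus C_w^\circ$ has infinite order in $\sG$. The case $w=\fl$ is clear.
\end{proof}

We use the following theorem of Cornut--Vatsal \cite[Corollary 2.10]{CV05}, which rests on Ratner's work. Let $\mathcal R\subset C$ be a finite set whose elements are distinct modulo rational elements, and let $U'\subset G_S(\widehat F)$ be open and compact. Then for $m\gg0$ the set
\[
\{(rcy_m)_{r\in\mathcal R}:c\in C\}\subset (X_{U'})^{\mathcal R}
\]
is a union of fibres of the coordinatewise reduced norm map to $(\widehat F^\times/F_+^\times\widehat F^{\times2}\nrd U')^{\mathcal R}$.

\begin{proposition}\label{nonvanish}
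We have $\Theta(\nu)\ne0$ for all but finitely many $\nu$.
\end{proposition}
\begin{proof}
Let $\F_0$ be a finite field containing $\mu_{2\ell}$ and the values of $\bar\phi$ and of the reduction $\bar\xi$ of $\hat\xi$. Write $\mu_{\ell^\infty}(\F_0)=\mu_{\ell^s}$. Every other $\ell$-power root of unity has trace zero to $\F_0$, and $[\F_0(\bar\nu):\F_0]$ is prime to $p$.

Let $m$ be large. The elements $c_b=1+b\ell^{m-s}\vartheta$, for $b\in\Z/\ell^s$, identify $\Z/\ell^s$ with $C_{m-s}/C_m$. They satisfy $\xi(c_b)=1$ and
\[
c_by_m\in y_m\,n(b\ell^{-s})\,U_\fl,\qquad n(x):=\begin{pmatrix}1&0\\x&1\end{pmatrix}.
\]
The subgroup $\nu^{-1}(\mu_{\ell^s})$ of $\sG/C_m$ is $\sG_{\rm tors}\times C_{m-s}/C_m$, and $\zeta=\bar\nu(c_1)$ has order $\ell^s$. Put
\[
\phi_\zeta(y)=\sum_{b\in\Z/\ell^s}\zeta^b\,\bar\phi\big(y\,n(b\ell^{-s})\big),
\]
and let $\mathcal R\ni1$ be a set of representatives in $C$ for $\sG_{\rm tors}$.

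Suppose that $\Theta(\nu)=0$. Taking the trace of $\bar\nu(c)^{-1}\Theta(\nu)$ to $\F_0$ gives
\[
\sum_{r\in\mathcal R}\bar\xi(r)\,\phi_\zeta(rcy_m)=0\qquad\text{for all }c\in C .
\]
Let $\varepsilon_K$ be the quadratic character of $K/F$. Choose $U'$, independent of $\nu$, fixing $\varepsilon_K\circ\nrd$ and all the $\phi_\zeta$. By Lemma \ref{rational} and the theorem of Cornut--Vatsal, for large $m$ we can move the argument with $r=1$ through its fibre under the reduced norm while fixing the others. Hence $\phi_\zeta$ factors through the reduced norm on the set where $\varepsilon_K(\nrd y)=\varepsilon_K(\nrd y_m)$. In other words, one of the two functions
\[
\phi_\zeta\pm(\varepsilon_K\circ\nrd)\phi_\zeta
\]
factors through the reduced norm. The two summands have the Hecke eigenvalues of $\bar T$ and of $\bar T\otimes\varepsilon_K$, which are irreducible and not isomorphic. So $\phi_\zeta=0$.

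Right translation by diagonal matrices in $U_\fl$ shows that $\phi_{\zeta'}=0$ for every $\zeta'$ of order $\ell^s$. By Fourier inversion, $\bar\phi$ is invariant under $n(\ell^{-1})$. This element and $\SL_2(\Z_\ell)$ generate $\SL_2(\Q_\ell)$. By strong approximation $\bar\phi$ factors through the reduced norm, so $\bar\phi=0$, a contradiction.
\end{proof}

Propositions \ref{bound} and \ref{nonvanish} prove Theorem \ref{heegner}.

\section{The local condition at an inert prime}\label{sec:local}

This section is purely local. Let $L=\Q_{p^2}$, with its two embeddings in $E$ indexed by $i\in\Z/2$. Fix integers $j\ge h\ge1$ with $p>4j+1$, and put
\[
t=j-h,\qquad \delta=\frac{2j}{p+1},\qquad\text{so that}\qquad 0<\delta<\tfrac12,\quad p\delta=2j-\delta .
\]
Let $\chi$ be the character of $L^\times/\Q_p^\times$ which, as a character of $G_L$, is crystalline with Hodge--Tate weights $(j,-j)$. Let $\xi$ be the Teichm\"uller lift of its reduction $\bar\chi$. For a $G_L$-lattice $Y$, let $\cL(Y)$ be the image of $H^1_f(L,Y)$ in $H^1(L,\bar Y)$.

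\begin{theorem}\label{local}
Let $T\subset V$ and $T'\subset V'$ be lattices in two-dimensional representations of $G_{\Q_p}$ with cyclotomic determinant. Suppose that $V$ is crystalline with Hodge--Tate weights $h,1-h$, and that $V'$ is potentially crystalline with Hodge--Tate weights $t+1,-t$ and inertial type $\xi\oplus\xi^{-1}$. Then every $G_{\Q_p}$-isomorphism $\bar T\cong\bar T'$ identifies $\cL(T\otimes\chi)$ with $\cL(T'\otimes\xi)$.
\end{theorem}

\subsection{\'Etale $\varphi$-modules}
Choose a uniformizer $\pi_0$ of $\Q_p$ and put $L_\infty=L(\pi_0^{1/p^\infty})$. Fontaine's covariant functor attaches to an $\F$-representation of $G_{L_\infty}$ a module $M=M_0\oplus M_1$ over $\F(\!(v)\!)$. It has $\F$-linear maps $\varphi:M_{i-1}\to M_i$, semilinear for $v\mapsto v^p$, which send bases to bases. The group $H^1(L_\infty,-)$ is $M/(\varphi-1)M$. Let $\nabla$ be the unique derivation of $M$ over $v\,d/dv$ that kills $\varphi(M)$.

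For a character $\eta$ of $G_L$, restriction $H^1(L,\eta)\to H^1(L_\infty,\eta)$ is injective unless $\eta$ is cyclotomic. In that case its kernel is spanned by the Kummer class of $\pi_0$ \cite[Lemma 5.4.2]{GLS15}.

Say that $\eta$ has \emph{weights} $(a_0,a_1)$ if it is the reduction of a crystalline character with these Hodge--Tate weights. Its module has a basis $e_0,e_1$ with
\[
\varphi(e_{i-1})\in\F^\times v^{-a_i}e_i,\qquad\text{and hence}\qquad\nabla e_i=a_ie_i .
\]
Give $v^me_i$ the valuation $m-(pa_{i-1}+a_i)/(p^2-1)$. Then $\varphi$ multiplies valuations by $p$, so elements of positive valuation lie in $(\varphi-1)M$.

By Fontaine--Laffaille theory \cite{FL82}, there are two possibilities for $\bar T$.
\begin{itemize}
\item \emph{Irreducible case.} The $G_L$-module $\bar T\otimes\bar\chi$ is $\eta_1\oplus\eta_2$, with weights $(j+h,\,1-h-j)$ and $(t+1,\,-t)$.
\item \emph{Reducible case.} There is an exact sequence $0\to\psi^+\to\bar T\to\psi^-\to0$ of $G_{\Q_p}$-modules, where $\eta^+=\psi^+\bar\chi$ has weights $(j+h,\,-t)$ and $\eta^-=\psi^-\bar\chi$ has weights $(t+1,\,1-h-j)$.
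\end{itemize}
Let $\eta$ be one of these four characters. It is neither trivial nor cyclotomic, so $H^0(L,\eta)=H^2(L,\eta)=0$ and $\dim H^1(L,\eta)=2$. Thus the two subspaces in Theorem \ref{local} are Lagrangian planes in a quadratic space of dimension four.

Let $l(\eta)\subset H^1(L,\eta)$ consist of the classes whose restriction to $L_\infty$ is a multiple of the class of $e_1$. It has dimension at most one. We claim that
\begin{equation}\label{line}
x_i\in\F[\![v]\!]+\F v^{-a_i}\ \ (i=0,1)\quad\Longrightarrow\quad x_0e_0+x_1e_1\in\F e_1+(\varphi-1)M .
\end{equation}
Indeed, $a_1\le0$, both $ve_i$ have positive valuation, and $v^{-a_0}e_0$ is a multiple of $\varphi(e_1)$. Finally, $e_0$ has positive valuation if $a_1<0$, and $\varphi(e_0)$ is a multiple of $e_1$ if $a_1=0$.

\subsection{Kisin modules and monodromy}
Put $u=v^{1/(p+1)}$, so that $v^\delta=u^{2j}$ and $u\,d/du=v\,d/dv$. Consider a class in $H^1_f(L,T\otimes\chi)$ (\emph{the crystalline case}) or in $H^1_f(L,T'\otimes\xi)$ (\emph{the tame case}). Let $\cE$ be the corresponding rank three lattice, and let $M$ be the $\varphi$-module of $\bar\cE$. Put $n=j+h$ in the crystalline case and $n=t+1$ in the tame case. The Hodge--Tate weights of $\cE$ lie in $[1-n,n]$.

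\begin{lemma}\label{lattice}
There is an $\F[\![u]\!]$-lattice $\fM=\fM_0\oplus\fM_1$ in $M\otimes\F(\!(u)\!)$ with the following properties, where $\varphi^*\fM$ is the lattice spanned by $\varphi(\fM)$.
\begin{enumerate}
\item[\rm(D)] In the crystalline case, $\fM_i$ has a basis in $M_i$. In the tame case, $\fM_0$ has a basis in $M_0\cup v^{-\delta}M_0$, and $\fM_1$ has a basis in $M_1\cup v^{\delta}M_1$.
\item[\rm(H)] $v^{n-1}\fM\subset\varphi^*\fM\subset v^{-n}\fM$.
\item[\rm(N)] $\nabla\fM\subset uv^{-1}\fM$.
\end{enumerate}
The lattice induced on any subquotient of $M$ has the same properties.
\end{lemma}
\begin{proof}
The representation $\cE[1/p]$ is crystalline over $L'=L(\pi_0^{1/(p+1)})$. Let $\fM$ be the reduction modulo $\varpi$ of its Kisin module over $L'$ \cite{Kis06}, in the covariant normalization. The Eisenstein polynomial $u^{p+1}-\pi_0$ reduces to $v$, so (H) holds.

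By functoriality, $\Delta=\Gal(L'L_\infty/L_\infty)$ acts on the Kisin module. It has order $p+1$, so $\fM$ has a basis $\underline e$ of eigenvectors. The eigenspaces of $\Delta$ in $M_i\otimes\F(\!(u)\!)$ are the $u^aM_i$. The fibre of the Kisin module at $u=0$ is, after inverting $p$, the crystalline Dieudonn\'e module over $L'$. So the characters that occur depend only on the inertial type, which is trivial in the crystalline case and $1\oplus1\oplus\xi^2$ in the tame case. The character $\xi^2$ has Hodge--Tate weights zero and its reduction has weights $(2j,-2j)$. Its lattice therefore satisfies $\varphi^*\fM=\fM$, and is spanned by $v^{-\delta}e_0$ and $v^\delta e_1$. This proves (D).

A Tate twist changes $\nabla$ by a constant. To prove (N) we may thus twist so that
\[
\varphi(\underline e)=\underline eA,\qquad A\text{ and }B:=v^rA^{-1}\text{ integral},\qquad r=2n-1\le p-2 .
\]
By \cite{Liu08}, the Frobenius pullback of the Kisin module to Breuil's ring is a strongly divisible lattice; in particular it is stable under monodromy (see \cite[Section 3]{EGH13} for coefficients and descent data). Its reduction is a Breuil module, which has the following description. It is free over $(\F_{p^2}\otimes\F)[u]/v^p$ with basis $\underline b=1\otimes\underline e$. Its submodule $\mathrm{Fil}^r$ is generated by $\underline bB$, and $\varphi_r(\underline bB)=c^r\underline b$, where $c\in\F_p^\times$ is the reduction of $-\pi_0/p$. It carries a $\Delta$-equivariant derivation $N$ over $-u\,d/du$ with
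\[
vN(\mathrm{Fil}^r)\subset\mathrm{Fil}^r,\qquad \varphi_r\circ vN=c\,N\circ\varphi_r .
\]
Since the representation is crystalline over $L'$, we have $N\equiv0\pmod u$.

Write $N\underline b=\underline bD$ and $B'=dB/du$. The last display gives a matrix $G$ with
\begin{equation}\label{mono}
v(DB-uB')\equiv BG,\qquad \varphi(G)\equiv cD\pmod{v^p}.
\end{equation}
So $G\equiv0\pmod u$, and the entries of $D$ involve only monomials $u^{pa}$ with $a>0$. By $\Delta$-equivariance, $a\equiv0\pmod{p+1}$ in the crystalline case, and $a\equiv0,\pm2j\pmod{p+1}$ in the tame case. Hence $D$ is divisible by $v^p$ in the first case and by $v^{p\delta}$ in the second. As $p\delta>2t+1$, in both cases $v^r$ divides $D$.

Multiplying the first congruence in \eqref{mono} by $v^{-1}B^{-1}=v^{-r-1}A$, we find that $B^{-1}uB'+v^{-1}G$ is integral. On the other hand $v^r\underline e=\varphi(\underline e)B$, so $\nabla\underline e=\underline e\,(B^{-1}uB'-r)$. This proves (N).

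The three properties are preserved by intersecting with a $\varphi$-submodule and by passing to a quotient. For (D) this uses that $\Delta$ has order prime to $p$.
\end{proof}

\begin{lemma}\label{rankone}
Let $\eta$ be a constituent of $\bar\cE$, with weights $(a_0,a_1)$ as listed above, or $(0,0)$ if $\eta$ is trivial. Let the $v^{\gamma_i}e_i$ span a lattice in its module satisfying {\rm(D)} and {\rm(H)}. In the crystalline case $\gamma_0=\gamma_1=0$. In the tame case
\[
\gamma_0=\begin{cases}-\delta&\text{if }a_1=1-h-j,\\0&\text{otherwise,}\end{cases}\qquad
\gamma_1=\begin{cases}\delta&\text{if }a_0=j+h,\\0&\text{otherwise.}\end{cases}
\]
\end{lemma}
\begin{proof}
Condition (H) says that $b_i:=a_i+\gamma_i-p\gamma_{i-1}$ lies in $[1-n,n]$. Note that $(p-1)\max|\gamma_i|\le\max|a_i-b_i|$.

In the crystalline case the right side is at most $2n-1<p-1$. The $\gamma_i$ are integers, so they vanish.

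In the tame case the right side is at most $2j$, so $|\gamma_i|<\frac12$. By (D), $\gamma_0\in\{0,-\delta\}$ and $\gamma_1\in\{0,\delta\}$. If $a_0=j+h$ and $\gamma_1=0$, then $b_0\ge j+h-\delta>t+1$. If $a_0\le t+1$ and $\gamma_1=\delta$, then $b_0\le t+1-2j+\delta<-t$. This determines $\gamma_1$. If $a_1=1-h-j$ and $\gamma_0=0$, then $b_1\le1-h-j+\delta<-t$. If $a_1\ge-t$ and $\gamma_0=-\delta$, then $b_1\ge-t+2j-\delta>t+1$. This determines $\gamma_0$.
\end{proof}

\begin{lemma}\label{ranktwo}
Suppose that a subquotient of $\bar\cE$ is an extension of the trivial character by $\eta\in\{\eta_1,\eta_2,\eta^+,\eta^-\}$. Then its class lies in $l(\eta)$, except possibly for $\eta=\eta^-$ in the tame case. In that case it is represented by $x_0e_0+x_1e_1$ with
\begin{equation}\label{excess}
x_0\in\F[\![v]\!]+\F v^{-t-1}+\F v^{-1},\qquad x_1\in\F[\![v]\!].
\end{equation}
\end{lemma}
\begin{proof}
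Work in the module of the subquotient. By Lemma \ref{rankone} and averaging over $\Delta$, we can choose $z_i\in\fM_i\cap M_i$ lifting $1$. Write
\[
\varphi(z_{i-1})=z_i+x_ie_i,\qquad x_i=\sum_m x_{i,m}v^m .
\]
The class is that of $x_0e_0+x_1e_1$. The second inclusion in (H) gives $\ord_vx_i\ge-n$. Since $\nabla\varphi=0$,
\[
\nabla z_i=-\sum_m(m+a_i)x_{i,m}v^me_i .
\]
So (N) gives $(m+a_i)x_{i,m}=0$ for $m\le\gamma_i-1$. Also $|m+a_i|<p$ for $-n\le m<0$.

It follows that $x_i\in\F[\![v]\!]+\F v^{-a_i}$ whenever $\gamma_i\ge0$. When $\gamma_0=-\delta$, the only further term allowed is $x_{0,-1}v^{-1}$. This occurs only in the tame case, for $\eta^-$, where it gives \eqref{excess}, and for $\eta_1$.

For $\eta_1$ in the tame case, $(\varphi^*\fM)_0$ has basis $z_0+x_0e_0$ and $v^{p\delta-j-h}e_0=v^{t-\delta}e_0$. It contains $v^tz_0$ by (H). Hence $\ord_vx_0\ge-\delta$, that is, $x_0\in\F[\![v]\!]$. We conclude by \eqref{line}.
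\end{proof}

The extra term in \eqref{excess} is controlled by the full rank three lattice.

\begin{lemma}\label{rankthree}
Let $T''\subset V'$ be a stable lattice whose reduction is a non-split extension $0\to\psi^+\to\bar T''\to\psi^-\to0$. Then $\cL(T''\otimes\xi)\to H^1(L,\eta^-)$ is not surjective.
\end{lemma}
\begin{proof}
The statement does not involve $\pi_0$. We choose $\pi_0\in\{p,p(1+p)\}$ so that $\bar T''$ stays non-split over $L_\infty$, and show that the image lies in $l(\eta^-)$.

Apply Lemma \ref{lattice} to a class in $H^1_f(L,T''\otimes\xi)$. By Lemma \ref{rankone}, there are $e_i^+,e_i^-,z_i\in M_i$, lifting the standard bases of the three graded pieces, such that
\[
\fM_0=\langle e_0^+,\ v^{-\delta}e_0^-,\ z_0\rangle,\qquad \fM_1=\langle v^\delta e_1^+,\ e_1^-,\ z_1\rangle .
\]
Let $(a_0^-,a_1^-)$ be the weights of $\eta^-$, and write
\[
\varphi(e^-_{i-1})\in\F^\times v^{-a_i^-}d_i,\qquad d_i=e_i^-+\mu_ie_i^+ .
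\]
Then $\varphi^*\fM$ contains $v^{-t-1}d_0$ and $v^{-t-1+\delta}d_1$. The second inclusion in (H) gives $\mu_0,\mu_1\in\F[\![v]\!]$.

We claim that $\mu_0(0)\ne0$. The character $\psi^+/\psi^-$ has weights $(2h-1,2h-1)$, so the basis vectors $\epsilon_i=e_i^+\otimes(e_i^-)^{-1}$ of its module have valuation $s=-(2h-1)/(p-1)\in(-1,0)$. The class of $\bar T''$ is therefore $\mu_0(0)[\epsilon_0]+\mu_1(0)[\epsilon_1]$. The classes $[\epsilon_i]$ are linearly independent, since a coboundary of negative valuation has valuation at most $ps$. The group $\Gal(L/\Q_p)$ exchanges the two components of the module, and hence the lines spanned by the $[\epsilon_i]$. The class of $\bar T''$ is non-zero and invariant under this group, which proves the claim.

Now write $\varphi(z_1)=z_0+x_0d_0+ye_0^+$. The coefficient $x_0$ is the one in \eqref{excess} for the quotient extension by $\eta^-$. The lattice $(\varphi^*\fM)_0$ has basis
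\[
\varphi(z_1),\qquad v^{-t-1}d_0,\qquad v^{t-\delta}e_0^+ ,
\]
and it contains $v^tz_0$. So $y\in\F[\![v]\!]$. Since $\nabla d_0=(t+1)d_0$,
\[
-\nabla z_0=\sum_m(m+t+1)x_{0,m}v^m\,d_0+\nabla(ye_0^+).
\]
Modulo $\F[\![v]\!]$, the coefficient of $e_0^+$ on the right is $t\,x_{0,-1}\mu_0(0)\,v^{-1}$. By (N) it vanishes, so $t\,x_{0,-1}=0$. Whether or not $t=0$, this gives $x_0\in\F[\![v]\!]+\F v^{-t-1}$, and \eqref{line} applies.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
In the irreducible case, Lemma \ref{ranktwo} shows that both planes lie in $l(\eta_1)\oplus l(\eta_2)$, so they are equal.

In the reducible case we have an exact sequence
\[
0\to H^1(L,\eta^+)\to H^1(L,\bar T\otimes\bar\chi)\to H^1(L,\eta^-)\to0,
\]
whose first term is Lagrangian. By Lemma \ref{ranktwo}, each of our planes meets $H^1(L,\eta^+)$ inside $l(\eta^+)$. Suppose that neither plane surjects onto $H^1(L,\eta^-)$. Then $l(\eta^+)$ is a line contained in both, and neither equals $H^1(L,\eta^+)$. An isotropic line in a four-dimensional quadratic space lies in at most two Lagrangians, so the planes coincide.

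For $T\otimes\chi$ the required non-surjectivity follows from Lemma \ref{ranktwo}. To treat $T'\otimes\xi$, call a stable lattice $T_0\subset V'$ with a surjection onto $\psi^-$ \emph{bad} if $\cL(T_0\otimes\xi)$ surjects onto $H^1(L,\eta^-)$. We show that no such lattice exists.

If $T_0$ is bad, then $\bar T_0=\psi^+\oplus\psi^-$ by Lemma \ref{rankthree}. So $\cL(T_0\otimes\xi)$ is the graph of a map $H^1(L,\eta^-)\to H^1(L,\eta^+)$ between dual Lagrangian planes. As the graph is isotropic, this map is alternating and has rank $0$ or $2$. Its image lies in $l(\eta^+)$, by Lemma \ref{ranktwo} applied to the quotient $\eta^+$. So it is zero.

Every class in $H^1_f(L,T_0\otimes\xi)$ therefore comes from $T_1=\ker(T_0\to\psi^+)$. The lattice $T_1$ still surjects onto $\psi^-$, and it is again bad. We obtain a strictly decreasing sequence of stable lattices, none contained in $\varpi T_0$. Their intersection is a stable submodule of rank one. But $V'$ is irreducible, since Frobenius exchanges the distinct characters $\xi$ and $\xi^{-1}$ in its inertial type. This contradiction finishes the proof.\qed

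\section{The proof of Theorem \ref{main}}\label{sec:proof}

We return to the setting of the Introduction. Put $S=S(f,\chi)$ and $\Sigma_p=\{\fp_\tau:\tau\in\Sigma\}$, so that $|\Sigma_p|=|\Sigma|$. Let $R\supset S$ be the set of primes $w\ne\fl$ at which $f$, $\chi$ or $K/F$ ramifies. For $\tau\in\Sigma$, put $h_\tau=k_\tau/2$ and $t_\tau=j_\tau-h_\tau$.

\subsection{A congruent pair in the Heegner range}
For $\fp\in\Sigma_p$, write $\hat\chi|_{C_\fp}=\xi_\fp\alpha_\fp$, where $\xi_\fp$ is the Teichm\"uller lift of the reduction. The group $C^\circ\cap(K^\times/F^\times)$ embeds in the roots of unity of $K$ by $x\mapsto x/\bar x$, so its order is prime to $p$. Hence the character $\prod\alpha_\fp$ of $C^\circ$ extends to a character $\alpha\equiv1\pmod\varpi$ of $C/K^\times$.

The character $\hat\chi\alpha^{-1}$ is locally algebraic, so it is the avatar of a Hecke character $\xi$. The infinity type of $\xi$ is trivial on $\Sigma$ and is that of $\chi$ elsewhere. Its component at $\fp\in\Sigma_p$ is $\xi_\fp$, and it agrees with $\chi$ on $C_w^\circ$ for $w\notin\Sigma_p$.

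\begin{proposition}\label{congruent}
There are a newform $g$ with $\bar T_g\cong\bar T_f$, a split prime $w_0\nmid p\fl$, and a set $Q$ of primes, with the following properties.
\begin{enumerate}[(a)]
\item $g$ has weight $2t_\tau+2$ at $\tau\in\Sigma$ and $k_\tau$ elsewhere. It is unramified outside $R\cup\Sigma_p\cup Q\cup\{w_0\}$.
\item At $\fp\in\Sigma_p$, it is supercuspidal of inertial type $\xi_\fp\oplus\xi_\fp^{-1}$.
\item At $w\in R$, its transfer to $G_S(F_w)$ contains $\theta_w^{-1}$, where $(U_w,\theta_w)$ is the type of $(f,\chi)$.
\item $Q$ is empty if $\epsilon(f,\chi)=+1$. Otherwise $Q$ consists of one $1$-admissible prime $\fq_0$, at which $g$ is an unramified twist of Steinberg.
\end{enumerate}
Moreover $\Sigma(g,\xi)=\emptyset$ and $\epsilon(g,\xi)=+1$.
\end{proposition}
\begin{proof}
Work on $G_S$, with the types of $(f,\chi)$, an auxiliary prime $w_0$, and a lattice $W$ in $\bigotimes\sigma_{k_\tau/2}\otimes\bigotimes\theta_w$ which is a tensor product of lattices. The form $f$ shows that $H(U,W)_\fm\ne0$.

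Let $\tau\in\Sigma$, and drop it from the notation. The cuspidal representation $\Pi(\xi_\fp)$ of $\mathrm{PGL}_2(\F_p)$ attached to $\xi_\fp$ is self-dual, and $\bar\sigma_j$ is a Jordan--H\"older factor of its reduction \cite[Lemma 3.1.1]{CDT99}. By the Clebsch--Gordan formula, $\bar\sigma_h=\bar\sigma_{j-t}$ is a factor of $\bar\sigma_j\otimes\bar\sigma_{t+1}$.

Define $W'$ by replacing $\sigma_h$ with $\sigma_{t+1}\otimes\Pi(\xi_\fp)$ for every $\tau\in\Sigma$. Then $\bar W$ is a subquotient of $\bar W'$, so $H(U,W')_\fm\ne0$ by \eqref{exact}. A newform contributing to this space satisfies (a)--(c) with $Q=\emptyset$.

Suppose that $\epsilon(f,\chi)=-1$, and pick $\fp\in\Sigma_p$. The form just constructed transfers to both $B_S$ and $B_{S\cup\{\fp\}}$, and one of these is definite. On the second algebra, condition (b) at $\fp$ is imposed by the character $\xi_\fp$ of the residue field of the maximal order. Assumption \ref{ass}(iii) and Chebotarev's theorem provide a $1$-admissible prime $\fq_0$. Proposition \ref{raise}, applied on the definite algebra with these types, gives a form satisfying (a)--(d).

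Clearly $\Sigma(g,\xi)=\emptyset$. By (b) and (d), the Jacquet--Langlands transfer of $\pi_{g,w}$ contains $\xi_w^{-1}$ for $w\in\Sigma_p\cup Q$. Together with (a) and (c), this gives $S(g,\xi)=S\cup\Sigma_p\cup Q$. By \eqref{sign},
\[
\epsilon(g,\xi)=(-1)^{|S|+|\Sigma|+|Q|+d}=(-1)^{|Q|}\epsilon(f,\chi)=+1.\qedhere
\]
\end{proof}

\subsection{Comparison of Selmer groups}
We identify $\bar T_{f,\chi\nu}$ with $\bar T_{g,\xi\nu}$ and call this module $\bar T_\nu$.

\begin{lemma}\label{compare}
For all but finitely many $\nu$, we have $\cL_w(f,\chi\nu)=\cL_w(g,\xi\nu)$ for every $w\notin Q$. If $Q=\{\fq_0\}$, the conditions at $\fq_0$ are the two distinct isotropic lines of the plane $H^1(K_{\fq_0},\bar T_\nu)$.
\end{lemma}
\begin{proof}
At $\fp\in\Sigma_p$ the character $\nu$ is trivial, and Theorem \ref{local} applies. At the other primes above $p$, both representations are crystalline in the Fontaine--Laffaille range, by Assumption \ref{ass}(i). Both conditions are then the group of Fontaine--Laffaille extensions, which depends only on $\bar T_\nu$ (\cite{FL82}, \cite[Lemma 4.5]{BK90}).

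At $w\nmid p\fl w_0$ outside $R\cup Q$, both conditions are the unramified one. If $w=\fl$, or if $w\in R\cup\{w_0\}$ is split, then $w$ has infinite decomposition group in $\Gamma^-$ by Lemma \ref{rational}. For almost all $\nu$, the groups $H^0(K_w,\bar T_\nu)$ and $H^2(K_w,\bar T_\nu)$ then vanish, and hence so does $H^1(K_w,\bar T_\nu)$.

Let $w\in R$ be non-split, so that $\nu_w=1$. If $\bar T_\nu$ has no trivial constituent at $w$, then $H^1(K_w,\bar T_\nu)=0$ by self-duality. Otherwise, Assumption \ref{ass}(iv) and purity show that $\pi_{f,w}$ is special and that $T_{f,\chi}$ is locally an extension of $\cO$ by $\cO(1)$. Then $w\in S$ and the transfer of $\pi_{f,w}$ is a character. So $U_w=G_S(F_w)$, and $\pi_{g,w}=\pi_{f,w}$ by Proposition \ref{congruent}(c). Thus $T_{g,\xi}$ is also an extension of $\cO$ by $\cO(1)$.

For each of the two lattices the local $H^1$ is torsion, by \eqref{purity}, while $H^1(K_w,\cO)$ is torsion-free. Hence each condition is the image of $H^1(K_w,\F(1))$. They agree, because $\bar T_\nu$ has only one submodule isomorphic to $\F(1)$ when $p\nmid q_w^2-1$.

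Finally, $\bar T_\nu=\F\oplus\F(1)$ at $\fq_0$. The condition for $f$ is the unramified line $H^1(K_{\fq_0},\F)$. By the argument just given, the condition for $g$ is $H^1(K_{\fq_0},\F(1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{heegner} and Proposition \ref{congruent}, $\Sel(g,\xi\nu)=0$ for almost all $\nu$. If $\epsilon(f,\chi)=+1$, Lemma \ref{compare} gives $\Sel(f,\chi\nu)=0$, which is the assertion.

Let $\epsilon(f,\chi)=-1$. By Lemma \ref{compare}, dropping the condition at $\fq_0$ from either Selmer group gives the same group $\Sel^{\fq_0}$. Its localization at $\fq_0$ is injective, because the kernel lies in $\Sel(g,\xi\nu)$. By Poitou--Tate duality the image is Lagrangian, so it is one of the two isotropic lines. It is not $\cL_{\fq_0}(g,\xi\nu)$, since $\Sel(g,\xi\nu)=0$. Therefore
\[
\Sel(f,\chi\nu)=\Sel^{\fq_0}\quad\text{has dimension one.}
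\]
On the other hand,
\[
\dim_\F\Sel(f,\chi\nu)=\dim_E\Sel_\BK(K,V_{f,\chi\nu})+\dim_\F\Sha(T_{f,\chi\nu})[\varpi].
\]
The Tate--Shafarevich group of the symplectic self-dual lattice $T_f\otimes\Ind_K^F\hat\chi\nu$ carries a non-degenerate skew-symmetric pairing \cite{Fla90}. As $p$ is odd, the last dimension is even, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The ring class characters of $\fl$-power conductor form finitely many cosets of the group of finite order characters of $\Gamma^-$. So it is enough to check Assumption \ref{ass} for finitely many characters $\chi$ of the same infinity type.

The field $\Q(f)$ generated by the $a_w(f)$ is totally real, so the Galois closure of $K\Q(f)$ is a CM field. Consider the primes $p$ whose Frobenius in it is complex conjugation. They have positive density. They split completely in $F$ and in $\Q(f)$, and every prime of $F$ above them is inert in $K$. This gives (ii), and (i) holds for large $p$.

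Condition (iv) holds for large $p$, because it concerns finitely many primes $w$, whose Weil--Deligne representations do not depend on $p$.

Since $f$ is not of CM type, for large $p$ the image of $G_F$ on $\bar T_f$ contains a conjugate of $\SL_2(\F_p)$ \cite{Dim05}. For our primes the traces lie in $\F_p$, and the determinant maps $G_K$ onto $\F_p^\times$. So $G_K$ and $G_F$ both have image $\GL_2(\F_p)$, and therefore so does $G_F\smallsetminus G_K$. This gives (iii).
\end{proof}

\end{document}
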